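\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\one}{\mathbf{1}}

\title{Doubly Exponential Growth of Multidimensional Ramsey Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R_r(d,n)$ be the least $N$ for which every $r$-edge-colouring of the Cartesian power $\square^dK_N$ has a copy of $\square^dK_n$ that is monochromatic in every direction. Gir\~ao, Kronenberg and Scott bounded these numbers by a double exponential in $n^d$ and asked whether one exponential would do. Mubayi later replaced $n^d$ by $n^{d-1}$. We show that two exponentials are necessary when $d\ge4$ and $r\ge16$, and also when $d\ge8$ and $r\ge2$. Moreover, if $r$ and $n$ are large in terms of $d$, then
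\[
n^{d-O(\sqrt d)}\log r\le\log\log R_r(d,n)\le(1+o(1))\,n^{d-1}\log r .
\]
Our construction also raises the lower bound for the grid Ramsey problem from quasipolynomial in $r$ to $2^{cr^{1/3}}$.
\end{abstract}

\section{Introduction}

Ramsey's Theorem \cite{Ramsey} guarantees a monochromatic $K_n$ in any $r$-edge-colouring of a large enough complete graph. For fixed $r\ge2$, the number of vertices required has been known to be exponential in $n$ since the work of Erd\H{o}s and Szekeres \cite{ES} and Erd\H{o}s \cite{Erdos47}. Later progress, including the breakthrough of Campos, Griffiths, Morris and Sahasrabudhe \cite{CGMS}, has refined these exponential bounds. For several extensions of the theorem, even the number of exponentials is unknown. In this paper we determine it for Cartesian products of cliques, in all but the lowest dimensions.

The graph $\square^dK_N$ has vertex set $[N]^d$, and two vertices are adjacent when they differ in exactly one coordinate, which is the \emph{direction} of the edge. A \emph{copy} of $\square^dK_n$ always means the subgraph induced by a box $A_1\times\dots\times A_d$ with $|A_i|=n$ for all $i$. In an edge-colouring, such a copy is \emph{monochromatic in every direction} if any two of its edges with the same direction have the same colour. We write $R_r(d,n)$ for the least $N$ that forces such a copy in every $r$-colouring of $\square^dK_N$. All logarithms are to base $2$.

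These numbers were introduced by Gir\~ao, Kronenberg and Scott \cite{GKS}, whose main theorem is that $R_r(d,n)\le r^{r^{C_drn^d}}$. The best previous upper bound is due to Mubayi \cite{Mubayi}.

\begin{theorem}[Mubayi]\label{thm:mubayi}
For all $d,r\ge2$ there is $c(d,r)$ such that $R_r(d,n)\le 2^{2^{c(d,r)n^{d-1}}}$ for all $n\ge2$.
\end{theorem}

In the other direction, the only known bound was the singly exponential one given by a random colouring, and it was asked in \cite{GKS} whether $R_r(d,n)$ has a singly exponential upper bound. Our main result shows that it does not. It also shows that the exponent $d-1$ in Theorem~\ref{thm:mubayi} is within $O(\sqrt d)$ of best possible.

\begin{theorem}\label{thm:main}
Let $d\ge4$ and $\kappa=\max\{\lfloor d/2\rfloor-1,\ d-2\sqrt d-73\}$. There are $c,r_0,n_0>0$, depending only on $d$, such that
\[
R_r(d,n)\ge 2^{r^{cn^{\kappa}}}
\]
for all $r\ge r_0$ and $n\ge n_0$. When $d=4$ we may take $r_0=16$.
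\end{theorem}

With a few more dimensions, two colours are enough for doubly exponential growth.

\begin{theorem}\label{thm:two}
There is an absolute constant $c>0$ such that $R_2(d,n)\ge 2^{2^{n^{c\sqrt d}}}$ whenever $d\ge8$ and $n$ is sufficiently large in terms of $d$.
\end{theorem}

The numbers $R_r(d,n)$ are nondecreasing in $r$. They are also nondecreasing in $d$, as one sees by repeating a colouring in every layer of a product with one more factor. We therefore obtain the following.

\begin{corollary}
Fix $d$ and $r$ with either $d\ge4$ and $r\ge16$, or $d\ge8$ and $r\ge2$. Then $R_r(d,n)=2^{2^{n^{\Theta(1)}}}$.
\end{corollary}

We also sharpen the upper bound. The constant $c(d,r)$ obtained in \cite{Mubayi} grows polynomially with $r$, although the same argument gives $O(d^2\log r)$ when combined with Erd\H{o}s's bound for complete partite hypergraphs \cite{Erdos64}. We show that $(1+o(1))\log r$ suffices in every dimension.

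\begin{theorem}\label{thm:upper}
For every $d\ge2$ there is $C_d$ such that $R_r(d,n)\le 2^{r^{n^{d-1}+C_d(n^{d-2}+\log n)}}$ for all $n,r\ge2$.
\end{theorem}

The case $d=n=2$ has a history of its own. Estimating $R_r(2,2)$ is the \emph{grid Ramsey problem}, which arises from Shelah's proof of the Hales--Jewett Theorem \cite{Shelah}. Shelah's argument gives $R_r(2,2)\le r^{\binom{r+1}2}+1$. Answering a question of Graham, Rothschild and Spencer \cite{GRS}, Conlon, Fox, Lee and Sudakov \cite{CFLS} proved the superpolynomial lower bound $2^{c(\log r)^{5/2}/\sqrt{\log\log r}}$, which is the best previous bound that we know of. The simplest case of our construction shows that the truth is exponential in a power of $r$.

\begin{theorem}\label{thm:grid}
There is $c>0$ such that $R_r(2,2)\ge 2^{cr^{1/3}}$ for all $r$.
\end{theorem}

To build our colourings, we treat the coordinates of a vertex as players who take turns to announce a bit. Each bit is a random function of the speaker's coordinate and of the conversation so far. The two ends of an edge produce two conversations, which part at some word. The key point is that, when the edge is moved in a second direction, the possible common beginnings of the two conversations form a \emph{critical} branching process. The parting word therefore takes only $O(\log^3N)$ values. We show that these values must vary a great deal inside a suitably monotone box, and we then colour them at random.

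Two features of this construction are borrowed from the Erd\H{o}s--Hajnal stepping-up lemma (see \cite{GRS}): we look at the first place where two binary words differ, and we spend colours on forcing monotonicity. The conversations are protocols in the usual sense of communication complexity \cite{KN}. The upper bound combines the approaches of \cite{GKS} and \cite{Mubayi} with H\"older's inequality.

Section~\ref{sec:lower} contains the proofs of Theorems~\ref{thm:grid} and~\ref{thm:main}. Theorem~\ref{thm:two} is proved in Section~\ref{sec:two} and Theorem~\ref{thm:upper} in Section~\ref{sec:upper}. Section~\ref{sec:conc} discusses the cases that remain open.

\section{Lower bound on $R_r(d,n)$}\label{sec:lower}

Let $s\ge2$ and $X=[N]^m$. (We need only $m=1$ in this section; larger $m$ is used in the next.) A \emph{protocol} with $s$ players and $T$ rounds is a function $\beta$ that assigns a bit $\beta(x,v)\in\F_2$ to each $x\in X$ and each binary word $v$ of length less than $sT$. The \emph{transcript} of $\bx=(x_1,\dots,x_s)\in X^s$ is the word $w(\bx)=w_1\cdots w_{sT}$ defined by
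\[
w_t=\beta(x_i,w_1\cdots w_{t-1}),\qquad\text{where } i\in[s] \text{ and } i\equiv t \pmod s .
\]
We say that player $i$ \emph{speaks} at time $t$. The protocol is \emph{additive} if there are functions $\beta_1,\dots,\beta_m$ with $\beta(x,v)=\sum_{l=1}^m\beta_l(x^{(l)},v)$ for all $x=(x^{(1)},\dots,x^{(m)})$ and all $v$. Words of equal length are ordered lexicographically.

We regard $X^s$ as the vertex set of a product of $s$ cliques. The \emph{fork} $f(e)$ of an edge $e$ is the longest common prefix of the transcripts of its ends. For $i\ne j$, an \emph{$(i,j)$-pencil} is the set of edges obtained from one edge in direction $i$ by letting its $j$th coordinate run through $X$.

\begin{lemma}\label{lem:protocol}
For all $s\ge2$ and $m\ge1$ there is $C$ such that, for every $N\ge2$, some additive protocol with $s$ players on $X=[N]^m$ has the following properties.
\begin{enumerate}
\item[(i)] The two ends of each edge have different transcripts.
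\item[(ii)] The edges of each pencil have at most $C\log^3N$ different forks.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T=\lceil\log(8s^2|X|^{s+1})\rceil$, so there are at most $2^T/8$ edges and at most $2^T/8$ pencils. Choose all the values of $\beta_1,\dots,\beta_m$ independently and uniformly at random. For distinct $x,x'\in X$ and any word $v$, we have $\beta(x,v)=\beta(x',v)$ with probability $1/2$. Also, the functions $\beta(\cdot,v)$ for different words $v$ are independent. The ends of a given edge therefore have the same transcript with probability $2^{-T}$, and (i) fails with probability at most $1/8$.

Now fix an $(i,j)$-pencil. Its edges have $i$th coordinates $x\ne x'$ and $l$th coordinate $z_l$ for each $l\notin\{i,j\}$. Call a word $v=v_1v_2\cdots$ \emph{alive} if the following hold for each $t\le|v|$:
\begin{itemize}
\item if $i$ speaks at time $t$, then $v_t=\beta(x,v_1\cdots v_{t-1})=\beta(x',v_1\cdots v_{t-1})$;
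\item if $l\notin\{i,j\}$ speaks at time $t$, then $v_t=\beta(z_l,v_1\cdots v_{t-1})$.
\end{itemize}
There is no condition when $j$ speaks. The fork of every edge in the pencil is alive.

Whether a word is alive depends only on the values of $\beta$ at its proper prefixes. An alive word has two alive extensions by one bit if $j$ speaks next. It has one or none, each with probability $1/2$, if $i$ speaks next. Otherwise it has exactly one. Let $Z_k$ be the number of alive words of length $ks$, so $Z_0=1$. Given the values of $\beta$ at words of length less than $(k-1)s$, it follows that $Z_k$ is a sum of $Z_{k-1}$ independent random variables, each with values in $\{0,1,2\}$ and mean $1$. By convexity, any such variable $\xi$ satisfies
\[
\E\exp(\theta\xi)\le\frac{1+\exp(2\theta)}2=\exp(\theta)\cosh\theta\le\exp(\theta+\theta^2).
\]
For $k\ge1$ and $\theta=1/(k+1)$ we have $\theta+\theta^2\le1/k$. Hence
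\[
\E\exp\Big(\frac{Z_k}{k+1}\Big)\le\E\exp\Big(\frac{Z_{k-1}}{k}\Big)\le\dots\le\exp(1).
\]
By Markov's inequality, $\Pr(Z_k\ge2T^2)\le\exp(1-2T)$ for each $k<T$. The probability that this happens for some pencil and some $k<T$ is at most $T2^T\exp(1-2T)/8<1/2$.

We may thus choose $\beta$ so that (i) holds and $Z_k<2T^2$ for all pencils and all $k<T$. A fork in a given pencil consists of an alive word of length $ks$, with $k<T$, followed by $i-1$ further bits. Each alive word of length $ks$ has at most two alive extensions by $i-1$ bits. So the pencil has at most $4T^3=O_{s,m}(\log^3N)$ forks.
\end{proof}

All our protocols from now on are given by Lemma~\ref{lem:protocol}. Put $M=\lfloor C\log^3N\rfloor$ and, separately for each pencil, number its forks with distinct elements of $[M]$. For an edge $e$ in direction $i$ and any $j\ne i$, the \emph{label} $\ell_j(e)\in[M]$ is the number given to $f(e)$ in the $(i,j)$-pencil containing $e$. Two edges of this pencil have the same value of $\ell_j$ exactly when they have the same fork.

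We will use two simple facts about forks.
\begin{enumerate}
\item[(F1)] If $e$ has direction $i$, then $|f(e)|\equiv i-1\pmod s$, since only player $i$ can be the first to act differently at its two ends. In particular, edges with different directions have forks of different lengths.
\item[(F2)] If $e$ and $g=\bx\by$ are edges at $\bx$ and $|f(g)|<|f(e)|$, then $w(\bx)$ begins with $f(e)$ but $w(\by)$ does not.
\end{enumerate}
These already give the bound for the grid, so we present that case first.

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Take $s=2$ and $m=1$, and colour each edge of $\square^2K_N$ with its label. In any copy of $\square^2K_2$, consider the two edges at one corner. By (F1) we can name them $e$ and $g$ so that $|f(g)|<|f(e)|$. By (F2), the edge opposite $e$ has an end whose transcript does not begin with $f(e)$. So these two parallel edges have different forks. They lie in the same pencil, and hence have different colours. Thus $R_r(2,2)>N$ whenever $r\ge C\log^3N$, which gives the theorem.
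\end{proof}

In higher dimensions we run one protocol for each small set of coordinates. At each vertex of a box, the lengths of the forks will order every such set, and we need a coordinate that comes after most of the others. The orders need not be consistent with each other, and the next lemma deals with this.

Call a pair of integers $u\ge1$, $s\ge2$ \emph{admissible} if $u+s\le d$ and every loopless digraph on $d$ vertices with minimum outdegree at least $u$ has a directed cycle of length at most $s$. (Two opposite arcs form a cycle of length $2$.) Let $\mathcal S$ be the family of sets $S\subseteq[d]$ with $2\le|S|\le s$, and suppose that each $S\in\mathcal S$ has a linear order $\prec_S$. An \emph{$i$-chain} of length $k$ is a sequence $(j_1,S_1),\dots,(j_k,S_k)$ in which $j_1,\dots,j_k$ are distinct elements of $[d]\setminus\{i\}$ and, for each $t\in[k]$,
\[
S_t\in\mathcal S,\qquad\{i,j_t\}\subseteq S_t\subseteq\{i,j_1,\dots,j_t\},\qquad j_t\prec_{S_t}i .
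\]

\begin{lemma}\label{lem:chain}
If $(u,s)$ is admissible then, for any choice of the orders $\prec_S$, some $i\in[d]$ has an $i$-chain of length $d-u$.
\end{lemma}

\begin{proof}
Suppose not. For each $i$ choose a longest $i$-chain, and draw an arc from $i$ to every $j\ne i$ that does not occur in it. All outdegrees are at least $u$, so the vertex set $Z$ of a shortest directed cycle belongs to $\mathcal S$. Let $i$ be the largest element of $Z$ under $\prec_Z$, and let $j$ follow $i$ on the cycle. Since the cycle is shortest, $j$ is the only outneighbour of $i$ in $Z$. So every element of $Z\setminus\{i,j\}$ occurs in the chosen $i$-chain, while $j$ does not. Appending $(j,Z)$ gives a longer $i$-chain, a contradiction.
\end{proof}

\begin{lemma}\label{lem:main}
Let $(u,s)$ be admissible and let $p=\sum_{t=1}^{s-1}\binom{d-1}{t}$. There are $c,n_0>0$, depending only on $d$, such that for all integers $q\ge2$ and $n\ge n_0$,
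\[
\log R_{2^pq}(d,n)\ge q^{cn^{d-u-s+1}} .
\]
\end{lemma}

\begin{proof}
Put
\[
k=d-u,\qquad D=d2^d,\qquad K=\frac{(n-1)^k}{D^d},\qquad c=\frac1{8D^{d+1}},\qquad N=\Big\lceil2^{q^{cn^{k-s+1}}}\Big\rceil .
\]
For each $S\in\mathcal S$, take a protocol with $m=1$ whose players are the elements of $S$. By projecting onto the coordinates in $S$, we obtain a transcript $w_S(\bx)$ for each $\bx\in[N]^d$. Each edge $e$ in a direction $i\in S$ also has a fork $f_S(e)$ and labels $\ell_{S,j}(e)\in[M]$ for $j\in S\setminus\{i\}$, where $M=O_d(\log^3N)$. As $k-s+1\ge1$, we can choose $n_0$, independently of $q$, so that for $n\ge n_0$ we have $M\le q^{4cn^{k-s+1}}$ and
\begin{equation}\label{eq:count}
M^{Dn^{s-1}}\le q^{n^k/(2D^d)}<q^{K-1}.
\end{equation}

We first define the colouring. For $i\in[d]$, let $I_i$ be the set of pairs $(S,j)$ with $i\in S\in\mathcal S$ and $j\in S\setminus\{i\}$, so $|I_i|\le D$. An edge $e$ in direction $i$ has a vector of labels
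\[
\lambda(e)=(\ell_{S,j}(e))_{(S,j)\in I_i}\in[M]^{I_i}.
\]
Call a map $[n]^{[d]\setminus\{i\}}\to[M]^{I_i}$ \emph{simple} if, for each $(S,j)\in I_i$, its $(S,j)$-component depends only on the coordinates in $S\setminus\{i\}$. There are at most $M^{Dn^{s-1}}$ simple maps. A uniformly random function $[M]^{I_i}\to[q]$ is constant on a given set of size at least $K$ with probability at most $q^{1-K}$. So, by \eqref{eq:count}, there is $h_i:[M]^{I_i}\to[q]$ that is nonconstant on the image of every simple map taking at least $K$ values.

For $S\in\mathcal S$ containing $i$, define the \emph{sign} $\sigma_S(e)$ to be $0$ if the end of $e$ with the smaller $i$th coordinate has the smaller value of $w_S$, and $1$ otherwise. Give $e$ the colour
\[
\big((\sigma_S(e))_{S\in\mathcal S,\ i\in S},\ h_i(\lambda(e))\big).
\]
Each direction uses at most $2^pq$ colours, and we may use the same palette for all directions.

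Suppose that a copy of $\square^dK_n$ is monochromatic in every direction. Identify it with $[n]^d$, preserving the order of each side. Since the signs are constant in each direction, $w_S$ is strictly monotone along every line of the copy whose direction lies in $S$. Let $\one_i$ be the $i$th unit vector and, for $\ba\in[n-1]^d$, let $e_i(\ba)$ be the edge from $\ba$ to $\ba+\one_i$. For $i,j\in S$, write $j\prec_S^{\ba}i$ if $|f_S(e_j(\ba))|<|f_S(e_i(\ba))|$. By (F1), this is a linear order on $S$.

Suppose that $j\prec^{\ba}_Si$, and that $\bb\in[n-1]^d$ agrees with $\ba$ on $S\setminus\{j\}$ and has $b_j>a_j$. We claim that
\begin{equation}\label{eq:distinct}
\ell_{S,j}(e_i(\ba))\ne\ell_{S,j}(e_i(\bb)).
\end{equation}
Indeed, the transcripts beginning with $v=f_S(e_i(\ba))$ form an interval in the lexicographic order. By (F2), this interval contains $w_S(\ba)$ but not $w_S(\ba+\one_j)$. By monotonicity it does not contain $w_S(\bb)$, so $f_S(e_i(\bb))\ne v$. The two edges project into the same $(i,j)$-pencil, and \eqref{eq:distinct} follows.

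For each $\ba\in[n-1]^d$, apply Lemma~\ref{lem:chain} to the orders $\prec^{\ba}_S$ to obtain a direction $i$ and an $i$-chain $(j_1,S_1),\dots,(j_k,S_k)$. There are at most $dD^k\le D^d$ possible outcomes. By the pigeonhole principle, there is a set $P$ of at least $K$ points that have the same outcome and agree in all coordinates outside $\{j_1,\dots,j_k\}$.

Let $\ba,\bb\in P$ be distinct, and take the least $t$ with $a_{j_t}\ne b_{j_t}$. By symmetry we may assume $a_{j_t}<b_{j_t}$. The two points agree on $\{i,j_1,\dots,j_{t-1}\}$, which contains $S_t\setminus\{j_t\}$. So \eqref{eq:distinct} gives $\lambda(e_i(\ba))\ne\lambda(e_i(\bb))$.

Finally, let $a$ be the common $i$th coordinate of the points of $P$. The edges of the copy with $i$th coordinates $a$ and $a+1$ are indexed by $[n]^{[d]\setminus\{i\}}$, and the restriction of $\lambda$ to them is a simple map. We have just shown that it takes at least $K$ values. So $h_i\circ\lambda$ is not constant on these edges, a contradiction. Hence $R_{2^pq}(d,n)>N$.
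\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A loopless digraph on $d$ vertices with minimum outdegree at least $\lceil d/2\rceil$ has more than $\binom d2$ arcs, and so has a cycle of length $2$. Thus $(u,s)=(\lceil d/2\rceil,2)$ is admissible for $d\ge4$. For this pair, $d-u-s+1=\lfloor d/2\rfloor-1$ and $p=d-1$.

Refining an argument of Chv\'atal and Szemer\'edi \cite{CS}, Shen \cite{Shen} proved that every digraph with $d$ vertices and minimum outdegree at least $u$ has a directed cycle of length at most $d/u+73$. Take $u=\lceil\sqrt d\rceil$ and $s=\lfloor\sqrt d\rfloor+73$. Then $d-u-s+1\ge d-2\sqrt d-73$, and the pair is admissible whenever the right-hand side is at least $1$.

So there is always an admissible pair with $d-u-s+1\ge\kappa$. Let $r_0=2^{p+1}$, which equals $16$ when $d=4$. For $r\ge r_0$, put $q=\lfloor r/2^p\rfloor$. Then $q\ge2$ and $2^pq\le r\le q^{p+2}$, so the theorem follows from Lemma~\ref{lem:main} after dividing $c$ by $p+2$.
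\end{proof}

\section{Lower bound on $R_2(d,n)$}\label{sec:two}

With two colours we cannot record the signs separately. Instead, we add a cubic expression in the signs to an expression involving the labels two at a time. The difference in degree will force most of the signs to be constant. To obtain an exponent that grows with $d$, we let each player hold several coordinates.

Let $k\ge1$ and $m=2k-1$. A \emph{$k$-system} on $[d]$ is a family $\mathcal B$ of $2m$-element subsets of $[d]$, called \emph{blocks}, such that
\begin{itemize}
\item any two blocks share at most one element;
\item each element lies in at most $12$ blocks; and
\item $k|\mathcal B|>3d$.
\end{itemize}

\begin{lemma}\label{lem:two}
If there is a $k$-system on $[d]$, then $\log\log R_2(d,n)\ge n^{k/3^{13}}$ for all sufficiently large $n$.
\end{lemma}

\begin{proof}
Put
\[
t=\big\lceil n^{1/3^{12}}\big\rceil,\qquad q=\Big\lfloor\frac{(t-1)^k}{13d\,2^m}\Big\rfloor,\qquad N=\big\lceil2^{2^{q/7}}\big\rceil .
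\]
It is enough to show that $R_2(d,n)>N$ when $n$ is large.

Split each block $B$ into two \emph{halves} of size $m$, and take an additive protocol with two players on $[N]^m$, each player holding the coordinates in one half. An edge $e$ of $\square^dK_N$ in a direction $i\in B$ then has a fork $f_B(e)$ and a label $\ell_B(e)\in[M]$, where $M=O_d(\log^3N)$. Its pencil is obtained by varying all coordinates in the half that does not contain $i$. As before, the sign $\sigma_B(e)\in\F_2$ is $0$ if the end with the smaller $i$th coordinate has the smaller transcript, and $1$ otherwise.

Choose $g:[M]^2\to\F_2$ whose restriction to $U\times V$ is not of the form $\alpha(u)+\alpha'(v)$ for any sets $U,V$ of size $q$. A random function fails with probability at most $M^{2q}2^{2q-q^2}$. This is less than $1$ for large $n$, since $M=O_d(2^{3q/7})$. Order the blocks arbitrarily, and give an edge $e$ in direction $i$ the colour
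\begin{equation}\label{eq:chi}
\chi(e)=\sum_{B<B'<B''}\sigma_B(e)\sigma_{B'}(e)\sigma_{B''}(e)+\sum_{B<B'}g\big(\ell_B(e),\ell_{B'}(e)\big)\in\F_2,
\end{equation}
where both sums run over blocks containing $i$.

Suppose that a box $A_1\times\dots\times A_d$ with sides of size $n$ is monochromatic in every direction. Given a pair $P\subseteq A_i$, consider the edges of the box whose two $i$th coordinates form $P$. For a block $B$ containing $i$, both $\sigma_B$ and $\ell_B$ depend on such an edge only through its coordinates in $B\setminus\{i\}$. Say that $P$ is \emph{mixed in $B$} if $\sigma_B$ is not constant on these edges. Say that $P$ is \emph{rich in $B$} if $\sigma_B$ is constant on them and $\ell_B$ takes at least $q$ values.

\begin{claim}\label{cl:three}
Each pair $P\subseteq A_i$ is mixed in at most two blocks and rich in at most one.
\end{claim}

The sets $B\setminus\{i\}$, for blocks $B$ containing $i$, are disjoint, so we can vary their coordinates independently. Suppose that $P$ is mixed in three blocks. For each of them choose two settings of the coordinates in $B\setminus\{i\}$ that give different signs, and fix all other coordinates. Sum \eqref{eq:chi} over the resulting eight edges. The product of the three varying signs contributes $1$. Every other term is independent of at least one of the three choices, and contributes $0$. But eight equal colours sum to $0$, a contradiction.

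Suppose instead that $P$ is rich in two blocks $B<B'$, and vary only the coordinates in these blocks. All signs stay constant, so $\chi=g(\ell_B,\ell_{B'})+\alpha(\ell_B)+\alpha'(\ell_{B'})$ for some functions $\alpha,\alpha'$. Since $\chi$ is constant, this contradicts the choice of $g$. This proves Claim~\ref{cl:three}.

\medskip

We now pass to a smaller box. For $i\in B$, each pair in $A_i$ has one of three \emph{types} in $B$: its sign is always $0$, its sign is always $1$, or it is mixed. The first two types are transitive: if $x<y<z$ and the pairs $xy$ and $yz$ have the same constant sign, then so does $xz$. It follows that any $a$ elements include at least $a^{1/3}$ whose pairs all have the same type. To see this, record for each element the sizes of the longest increasing chains of the first two types that end there. If all these sizes are less than $a^{1/3}$, then at least $a^{1/3}$ elements have the same record, and all pairs among them are mixed.

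Applying this once for each block containing $i$, we find $A_i'\subseteq A_i$ of size $t$ whose pairs have a single type in each of these blocks. Say that $i$ is \emph{mixed in $B$} if this type is mixed, and \emph{plain in $B$} otherwise. Types and richness always refer to the original box. Identify each $A_i'$ with $[t]$, preserving order. If $j$ is plain in $B$, then the transcripts for $B$ are strictly monotone along every line of $[t]^d$ in direction $j$.

For $\ba\in[t-1]^d$, let $P_i=\{a_i,a_i+1\}$ and let $e_i(\ba)$ be the edge from $\ba$ to $\ba+\one_i$. Given a block $B$, put $\tau_i=|f_B(e_i(\ba))|$ for $i\in B$. Say that $i$ is \emph{late in $B$} if it is plain and at least $k$ plain elements $j$ of the other half have $\tau_j<\tau_i$.

\begin{claim}\label{cl:late}
For every $\ba$, each block has at least $k$ elements that are mixed or late in it.
\end{claim}

We may assume that fewer than $k$ elements are mixed, so each half has at least $m-(k-1)=k$ plain elements. In each half, take the $k$th smallest value of $\tau_i$ over its plain elements. By (F1) the two values differ. In the half with the larger value, all but at most $k-1$ of the plain elements are late. So at least $k$ elements of this half are mixed or late, proving Claim~\ref{cl:late}.

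\begin{claim}\label{cl:rich}
Let $i\in B$, and choose $\ba\in[t-1]^d$ uniformly at random. The probability that $i$ is late in $B$ but $P_i$ is not rich in $B$ is at most $2^mq/(t-1)^k$.
\end{claim}

We may assume that $i$ is plain. Fix a set $J$ of $k$ plain elements of the other half, and condition on the coordinates of $\ba$ outside $J$. These determine $P_i$, and we suppose that $P_i$ is not rich in $B$. The points of $[t]^d$ with the given coordinates outside $J$ form a copy of $[t]^J$. For a word $v$, let $W(v)$ be the set of these points whose transcript for $B$ begins with $v$.

We show by induction on $|v|$ that each nonempty $W(v)$ is a product of intervals. This holds for the empty word, so suppose that it holds for $v$. Since the protocol is additive, the next bit of the transcript has the form $\sum_{j\in J}b_j(x_j)$ on $W(v)$. If two of the functions, say $b_j$ and $b_{j'}$, were nonconstant on their intervals, then $W(v)$ would contain a rectangle in directions $j,j'$ around which the next bit alternates. Its two edges in direction $j$ would have opposite signs, although $j$ is plain. So the next bit depends on at most one coordinate. It is monotone in that coordinate because the transcripts are. Hence $W(v0)$ and $W(v1)$ are empty or products of intervals.

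Let $Q$ be the set of remaining choices of $\ba$ for which $\tau_j<\tau_i$ for all $j\in J$. If $\ba\in Q$ and $v=f_B(e_i(\ba))$, then (F2) shows that $\ba\in W(v)$ and $\ba+\one_j\notin W(v)$ for every $j\in J$. So $\ba$ is the top corner of $W(v)$, and is determined by $v$. The edges $e_i(\ba)$ with $\ba\in Q$ therefore have distinct forks. As they lie in one pencil, they have distinct labels. Since $P_i$ is neither mixed nor rich, we get $|Q|<q$. There are $(t-1)^k$ remaining choices of $\ba$ and at most $2^m$ choices of $J$, so Claim~\ref{cl:rich} follows.

\medskip

There are at most $12d$ pairs $(i,B)$ with $i\in B$. By Claim~\ref{cl:rich} and the choice of $q$, there is an $\ba$ for which $P_i$ is rich in $B$ whenever $i$ is late in $B$. By Claim~\ref{cl:late}, at least $k|\mathcal B|>3d$ pairs $(i,B)$ then have $P_i$ mixed or rich in $B$. This contradicts Claim~\ref{cl:three}.
\end{proof}

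\begin{proof}[Proof of Theorem~\ref{thm:two}]
The $28$ two-element subsets of $[8]$ form a $1$-system. For $k\ge4$, let $m=2k-1$ and choose a prime $p$ with $2m<p<4m$. On the ground set $[2m]\times\mathbb Z_p$, take the $12p$ blocks
\[
\{(a,\mu a+\nu):a\in[2m]\},\qquad\mu\in[12],\ \nu\in\mathbb Z_p .
\]
As $p>2m>12$, two blocks share at most one point. Each point lies in exactly $12$ blocks, and $12pk>6mp$. So this is a $k$-system on $2mp\le8m^2\le32k^2$ points.

Given $d\ge8$, take $k=1$ if $d<512$, and $k=\lfloor\sqrt{d/32}\rfloor$ otherwise. In both cases $k\ge\sqrt d/23$, and there is a $k$-system on at most $d$ points. The theorem follows from Lemma~\ref{lem:two}, since $R_2(d,n)$ is nondecreasing in $d$.
\end{proof}

\section{Upper bound on $R_r(d,n)$}\label{sec:upper}

Call a box in an $r$-coloured $\square^dK_N$ \emph{layered} if there are functions $c_1,\dots,c_d$ with values in $[r]$ such that each edge of the box in direction $i$, with lower end $\ba$, has colour $c_i(a_1,\dots,a_i)$. Our first lemma combines the consistent boxes of \cite{GKS} with the Erd\H{o}s--Rado step used in \cite{Mubayi}. It allows the last side to be much longer than the others.

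\begin{lemma}\label{lem:layered}
Let $d\ge1$, $r\ge2$, $2\le t\le L$ and $N\ge r^{(d+1)!\,t^{d-1}L}$. Every $r$-colouring of $\square^dK_N$ has a layered box whose first $d-1$ sides have size $t$ and whose last side has size $L$.
\end{lemma}

\begin{proof}
If the pairs from a set of $\rho^L$ integers are coloured with $\rho\ge2$ colours, then there are $L$ elements among which the colour of a pair depends only on its smaller member. (Repeatedly select the least remaining element and pass to its largest monochromatic neighbourhood.) This proves the case $d=1$.

For $d\ge2$, let $N'=r^{d!\,t^{d-1}}$. By induction, each layer $[N']^{d-1}\times\{z\}$ has a layered $(d-1)$-dimensional box with all sides of size $t$. There are at most $(N')^{(d-1)t}r^{(d-1)t^{d-1}}$ choices for its sides and its functions $c_1,\dots,c_{d-1}$. Since
\[
(d-1)\,d!\,t^d+(d-1)t^{d-1}+t^{d-1}L\le(d+1)!\,t^{d-1}L,
\]
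some choice occurs for at least $\rho^L$ values of $z$, where $\rho=r^{t^{d-1}}$. Colour each pair of these values by the list of colours of the $t^{d-1}$ edges joining the two corresponding boxes. The observation in the first paragraph now gives the last side.
\end{proof}

We next count boxes. Let $k=d-1\ge1$, and choose $x_{i,l}\in[t]$ independently and uniformly for $i\in[k]$ and $l\in[n]$. Put $Q=\prod_{i=1}^k\{x_{i,1},\dots,x_{i,n}\}$ and, for $F\subseteq[t]^k$, write $\pi(F)=\Pr(Q\subseteq F)$. The following is a standard property of complete partite hypergraphs (see \cite{CL,Hatami}), and we recall the short proof.

\begin{lemma}\label{lem:holder}
If $F\subseteq[t]^k$ is partitioned into $\rho$ sets, then one of them, say $F'$, satisfies $\pi(F')\ge\rho^{-n^k}\pi(F)$.
\end{lemma}

\begin{proof}
For any sets $F_\omega\subseteq[t]^k$ indexed by $\omega\in[n]^k$, we have
\begin{equation}\label{eq:holder}
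\Pr\big((x_{1,\omega_1},\dots,x_{k,\omega_k})\in F_\omega\text{ for all }\omega\big)\le\prod_{\omega}\pi(F_\omega)^{1/n^k}.
\end{equation}
Indeed, conditional on the variables $x_{i,l}$ with $i\ne1$, the probability on the left factorises as $Y_1\cdots Y_n$, where $Y_l$ accounts for the conditions with $\omega_1=l$. H\"older's inequality bounds its expectation by $\prod_l(\E Y_l^n)^{1/n}$. Each $\E Y_l^n$ is a probability of the same form, with $F_\omega$ replaced by $F_{(l,\omega_2,\dots,\omega_k)}$. Repeating this in the other coordinates gives \eqref{eq:holder}. Now $\pi(F)$ is a sum of $\rho^{n^k}$ probabilities of this form in which every $F_\omega$ is one of the parts, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $t=dn^2r^{dn^{d-2}}$, $L=2tr^{n^{d-1}+1}$ and $N=r^{(d+1)!\,t^{d-1}L}$. Then
\[
\log N\le r^{n^{d-1}+O_d(n^{d-2}+\log n)},
\]
so it suffices to show that $R_r(d,n)\le N$. By Lemma~\ref{lem:layered}, we may work in a layered box $[t]^k\times[L]$.

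The values of $c_1,\dots,c_k$ partition $[t]^k$ into $r^k$ classes. By Lemma~\ref{lem:holder}, some class $F$ has $\pi(F)\ge r^{-kn^k}$. By the same lemma, for each $z\in[L]$ there is $F_z\subseteq F$ on which $c_d(\cdot,z)$ is constant and for which
\[
\pi(F_z)\ge r^{-n^k}\pi(F)\ge r^{-dn^k}.
\]

Call $Q$ \emph{proper} if all its sides have size $n$. Fix $z$, a coordinate $i\in[k]$ and distinct $l,l'\in[n]$. Given the other sides of $Q$, let $Y$ be the proportion of $x\in[t]$ such that replacing the $i$th side by $\{x\}$ gives a subset of $F_z$. Then $\E Y^n=\pi(F_z)$, and so
\[
\Pr(Q\subseteq F_z\text{ and }x_{i,l}=x_{i,l'})=\frac{\E Y^{n-1}}t\le\frac{\pi(F_z)^{1-1/n}}t\le\frac{\pi(F_z)}{dn^2}.
\]
There are fewer than $dn^2/2$ choices of $i$ and $\{l,l'\}$. Hence $Q$ is proper and contained in $F_z$ with probability at least $\pi(F_z)/2$. Conditional on $Q\subseteq F$, this probability is at least $r^{-n^k}/2$.

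By averaging, some proper $Q\subseteq F$ lies in $F_z$ for at least $Lr^{-n^k}/2\ge rn$ values of $z$. Among these, choose a set $Z$ of $n$ values for which $c_d(\cdot,z)$ takes the same value on $Q$. Each of $c_1,\dots,c_d$ is constant on $Q\times Z$, so this copy of $\square^dK_n$ is monochromatic in every direction.
\end{proof}

\section{Concluding remarks}\label{sec:conc}

Our lower bounds for fixed $r$ need a pair of values of one coordinate whose labels vary in at least two other directions. We cannot guarantee such a pair when $d\le3$. In particular, the question from \cite{GKS} of whether $R_2(2,n)$ is superexponential remains open.

\begin{problem}
Let $d\in\{2,3\}$. Is there a fixed $r$ for which $R_r(d,n)$ is doubly exponential in a power of $n$?
\end{problem}

For large $d$ and $r$, the correct power of $n$ lies between $d-2\sqrt d-O(1)$ and $d-1$. The loss in the lower bound comes from Lemma~\ref{lem:chain}, which has to allow for protocols that order the coordinates inconsistently. We do not know whether this reflects the truth.

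\begin{problem}
Is there an absolute constant $C$ such that $\log\log R_r(d,n)\ge n^{d-C}$ whenever $r$ and $n$ are large in terms of $d$?
\end{problem}

Finally, let $M_d(n)$ be the least $N$ such that every injective function $[N]^d\to\mathbb R$ is monotone in each direction on some box with sides of size $n$, as studied by Fishburn and Graham \cite{FG}. Since $M_d(n)\le R_2(d,n)$, Theorem~\ref{thm:upper} gives $M_d(n)\le2^{2^{(1+o(1))n^{d-1}}}$. For $d=3$, this halves the top exponent in the bound of Buci\'c, Sudakov and Tran \cite{BST}. For $d=2$, a singly exponential bound was proved by \c{C}i\c{c}eksiz, Jin, R\"aty and Tomon \cite{CJRT}. Our colourings do not come from arrays, so they give no lower bound on $M_d(n)$.

\begin{problem}
Is there a $d$ for which $M_d(n)$ is doubly exponential in a power of $n$?
\end{problem}

\end{document}
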